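\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}{Fact}
\newtheorem{claim}{Claim}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\B}{\mathbf{B}}
\newcommand{\Sh}{\mathsf{S}}
\newcommand{\Fi}{\mathsf{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vari}{\operatorname{var}}
\newcommand{\sd}{\mathbin{\triangle}}

\begin{document}

\title[Isomorphism of infinite equilibrium measures]{Isomorphism of infinite equilibrium measures on countable Markov shifts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the invariant measures, finite or infinite, of recurrent Walters potentials on countable Markov shifts. These include all irreducible recurrent Markov chains. The finite ones are known to be Bernoulli up to a period. We prove that two such systems are isomorphic if and only if they have the same period, the same Krengel entropy and a common ergodic extension. One case of infinite entropy is excluded. After multiplication by a Bernoulli shift of infinite entropy, the classification holds with no exception. We then give an analytic test for the existence of a common extension. It shows that all centered random walks on $\Z$ with finite variance and a given period are isomorphic up to normalization, that the same holds on $\Z^2$, and that towers of Pomeau--Manneville type are classified by three numbers.
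\end{abstract}

\maketitle

\section{Introduction}

\subsection{Countable Markov shifts}
Let $\Sigma$ be the space of one-sided infinite paths in a directed graph with at most countably many vertices, called \emph{states}, and let $T$ be the left shift. We always assume that the graph is strongly connected and is not a single cycle. Its \emph{period} is the greatest common divisor of the lengths of its cycles. For $\phi:\Sigma\to\mathbb R$, let $\vari_n\phi$ be the supremum of $|\phi(x)-\phi(y)|$ over paths with the same first $n$ states, and put $\phi_n=\sum_{i<n}\phi\circ T^i$. We call $\phi$ \emph{Walters} if the numbers
\[
\delta_k(\phi):=\sup_{n\ge1}\vari_{n+k}\phi_n\qquad(k\ge1)
\]
are finite and tend to zero. Summable variations imply this condition.

\subsection{Equilibrium measures}
Sarig's generalized Ruelle--Perron--Frobenius theorem attaches a conservative invariant measure, the \emph{RPF measure}, to every recurrent Walters potential of finite Gurevich pressure \cite{S01,S09}. For a positive recurrent potential this measure is finite, and it is the only candidate for an equilibrium measure. For a null recurrent potential it is infinite, and it takes the place of the equilibrium measure. We need only the following properties, in which $L_\phi f(x)=\sum_{Ty=x}e^{\phi(y)}f(y)$.

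\begin{definition}
A \emph{Walters system} is the natural extension of a conservative shift invariant measure $m$ on $\Sigma$ which is finite and positive on non-empty cylinders and satisfies $L_\phi^*m=m$ for some Walters function $\phi$.
\end{definition}

For an RPF measure, $\phi$ is the normalized potential (see \cite{S09} or \cite[Section 4]{Daon}). An irreducible recurrent Markov chain with its stationary measure is the case where $\phi$ depends on two coordinates.

\subsection{Entropy and similarity}
By a \emph{system} we mean an invertible conservative measure preserving transformation of a standard $\sigma$-finite measure space. The transformation is always denoted by $T$. Isomorphisms and factor maps preserve the measure exactly. If $X$ is ergodic and $0<m(A)<\infty$, let $X_A$ be the induced probability preserving system. The \emph{Krengel entropy} $h(X)=m(A)h(X_A)$ does not depend on $A$ \cite{Kr}.

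Two ergodic systems are \emph{similar} if they are factors of a common ergodic system. This is Aaronson's notion \cite[Chapter 3]{A97}, except that he allows the measures to be rescaled. Any two ergodic probability preserving systems are similar, so the relation plays no role in the classical theory. In infinite measure it does. Similar Markov chains have asymptotically equal \emph{return sequences} $m[s]^{-1}\sum_{k<n}p^{(k)}_{ss}$, where $s$ is any state \cite{A77}, \cite[Section 3.3]{A97}.

Given a state $s$, let $x_0$ be the first excursion from $s$ under $m(\,\cdot\,|[s])$, and let $\ell$ be its length. We call a Walters system \emph{regular} if, for some state, the Shannon entropies satisfy
\begin{equation}\label{regular}
H(\ell)<\infty\qquad\text{or}\qquad H(x_0\,|\,\ell)=\infty .
\end{equation}
This holds if $\EE\log\ell<\infty$, and in particular if $m$ is finite. We will see that it also holds whenever $h(X)<\infty$, and for every recurrent random walk on $\Z$ or $\Z^2$.

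\subsection{The isomorphism problem}
Finite irreducible Markov chains are Bernoulli up to a period \cite{FO,ASS}, so by Ornstein's theorem \cite{O} they are classified by entropy and period. Sarig \cite{S11} extended this to equilibrium measures of potentials with summable variations on countable Markov shifts, and Daon \cite{Daon} extended it to Walters potentials.

Much less is known in the null recurrent case, even for Markov chains. The closest earlier work we know of is due to Aaronson and Keane \cite{AK}. They introduced an equivalence relation on renewal sequences which, together with relative Ornstein theory, gives a sufficient condition for isomorphism. They applied it to random walks on $\Z$ with a finite seventh moment, and to walks on $\Z^2$. Aaronson, Liggett and Picco \cite{ALP} lowered the moment condition on $\Z$ to $L^2\sqrt{\log^+L}$. We know of no earlier necessary and sufficient condition for the isomorphism of null recurrent chains.

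\subsection{Results}
Let $\B$ be the Bernoulli shift on $[0,1]^\Z$ with Lebesgue marginals. Our main result is the following.

\begin{theorem}\label{main}
Let $X$ and $Y$ be Walters systems.
\begin{enumerate}
\item $X\times\B$ and $Y\times\B$ are isomorphic if and only if $X$ and $Y$ are similar and have the same period.
\item If $X$ and $Y$ are regular, then they are isomorphic if and only if they are similar, have the same period and have the same Krengel entropy.
\end{enumerate}
\end{theorem}

No regular variation, ratio limit property or other regularity of the tails of the return times is assumed. For probability measures, similarity and regularity are automatic, and we get back the classification above. We do not classify the non-regular systems before multiplication by $\B$.

We also prove an analytic sufficient condition for similarity, Proposition \ref{wiener}. It leads to the next two theorems.

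\begin{theorem}\label{walks}
Let $D\in\{1,2\}$. The shifts of any two irreducible random walks on $\Z^D$ with mean zero, finite variance and the same period are isomorphic, after one of the invariant measures is multiplied by a constant.
\end{theorem}

On $\Z$ the moment condition is optimal. A walk of infinite variance has return probabilities $o(n^{-1/2})$, hence a different return sequence.

For the next theorem, let $\mu$ be an invariant probability on a full shift over a countable alphabet with $L_\phi^*\mu=\mu$, where $\vari_n\phi\le C\vartheta^n$ for all $n\geq1$ and some $\vartheta<1$. Consider the tower over its natural extension with height $\ell(x_0)$ and base of measure $a$. We say that the tower has \emph{type $(\alpha,c)$}, where $0<\alpha<1$ and $c>0$, if
\begin{equation}\label{type}
\sum_n n^\alpha\,\bigl|a\,\mu(\ell=n)-cn^{-1-\alpha}\bigr|<\infty .
\end{equation}
Interval maps with an indifferent fixed point are the usual source of such towers. An example is the natural extension of the map of \cite{LSV} with left branch $x+2^\gamma x^{1+\gamma}$, for $\gamma=1/\alpha>1$.

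\begin{theorem}\label{PM}
Two such towers, of types $(\alpha,c)$ and $(\alpha',c')$, are isomorphic if and only if $\alpha=\alpha'$, $c=c'$ and their Krengel entropies are equal.
\end{theorem}

In general, similarity cannot be replaced by equality of return sequences. Proposition \ref{example} gives a continuum of pairwise non-isomorphic aperiodic Markov chains with the same finite entropy and asymptotically equal return sequences.

\subsection{Main idea and organization of the proof}
Ornstein's argument uses the fact that a process which is close to an independent one in distribution and in entropy is close to it in $\bar d$. In infinite measure this is not enough. Changing one return time displaces the whole future, and local statistics do not control such displacements.

We view an orbit as a tiling of $\Z$ by excursions and merge the tiles at random into long ones. We then \emph{shake} the tiling: we move the endpoints independently and fill the new tiles afresh. A tiling whose contents are nearly independent, given a sparse frame, hardly changes in $\bar d$ when it is shaken. On the other hand, two tilings whose endpoints can be matched within a bounded distance become $\bar d$-close when they are shaken. Similarity provides such a matching. Together these two facts replace Ornstein's.

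Section \ref{reduction} reduces part (1) of Theorem \ref{main} to aperiodic towers over nearly independent processes, and Section \ref{lemmas} has three lemmas on these towers. Section \ref{copying} carries out the argument just described. In Section \ref{ornstein} we deduce part (1) by the category method of Burton and Rothstein \cite{BR}, and we remove the factor $\B$ using Thouvenot's relative theory. The applications are in Section \ref{similarity}.

\section{Reduction to aperiodic towers}\label{reduction}

Fix a countable alphabet in which every letter $x$ has a length $\ell(x)\in\N$. The length of a word is the sum of the lengths of its letters. A \emph{tile} is an interval $[s,s+\ell(x))\subset\Z$ labelled by $x$. A \emph{tiling} is a partition of $\Z$ into tiles, and the left endpoints of the tiles are its \emph{cuts}.

Let $(x_k)_{k\in\Z}$ be a stationary process of letters with law $\mu$, and let $a>0$. The \emph{tower} over this process is the shift on tilings with the following invariant measure. The \emph{base} $A=\{0\text{ is a cut}\}$ has measure $a$, and conditionally on $A$ the sequence of labels, indexed from the origin, has law $\mu$.

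\begin{definition}
Let $\mu^-$ and $\mu^+$ be the laws of $x_{<0}$ and $x_{\ge0}$, and let $0\le\eps<\infty$. The process is \emph{$\eps$-independent} if
\[
e^{-\eps}\,\mu^-\times\mu^+\le\mu\le e^{\eps}\,\mu^-\times\mu^+ .
\]
An \emph{$\eps$-presentation} of a system is an isomorphism with a tower over a non-constant $\eps$-independent process. A system is \emph{almost renewal} if it has an $\eps$-presentation for every $\eps>0$. It is \emph{regular} if some presentation satisfies \eqref{regular}.
\end{definition}

The following operations preserve $\eps$-independence, because they produce the new past and future from the old ones using independent randomness.
\begin{itemize}
\item Replacing each letter, independently, by a random letter whose law depends only on the old one.
\item Grouping the letters into consecutive $n$-tuples.
\item \emph{$p$-thinning}: each cut is kept independently with probability $p$, and the words between consecutive kept cuts are the new letters.
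\end{itemize}
The $p$-thinning of a tower $X$ has base measure $pa$. It is an extension of $X$ and a factor of $X\times\B$. Thinning is used to regularize return times in \cite{AS,Sp}, in a finite measure setting.

The coordinates of $\B$ along an excursion can be coded by a single uniform variable. So for every ergodic system $X$ we have $(X\times\B)_A\cong X_A\times\B$ over $X_A$. In particular $X\times\B$ is ergodic.

\begin{lemma}\label{period}
Let $X$ be a tower over an $\eps$-independent process, and let $d$ be the greatest common divisor of the lengths that occur. Then $X$ is ergodic. A measurable $\chi:X\to\Z/n\Z$ with $\chi\circ T=\chi+1$ exists if and only if $n$ divides $d$. The same is true of $X\times\B$.
\end{lemma}

\begin{proof}
Let $\sigma$ be the shift on sequences of letters. On the base, such a $\chi$ satisfies $\chi\circ\sigma=\chi+\ell(x_0)$. Approximate $\chi$ in probability by functions of $x_{-r},\dots,x_r$. The identity $\chi=\chi\circ\sigma^r-\sum_{0\le k<r}\ell(x_k)$ shows that $\chi$ is a function of $x_{\ge0}$. Using $\sigma^{-r-1}$ instead, it is a function of $x_{<0}$. Since $\mu$ is equivalent to $\mu^-\times\mu^+$, it is constant on the base. Hence $n$ divides every length. The converse is clear.

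The same argument applied to an invariant function gives ergodicity. It does not use countability of the alphabet, so it applies to $X\times\B$.
\end{proof}

Thus $d$ does not depend on the presentation. We call it the \emph{period}, and say that $X$ is \emph{aperiodic} if $d=1$.

\begin{lemma}\label{walters}
A Walters system is almost renewal. So is any tower over it whose height depends only on the current state.
\end{lemma}

\begin{proof}
Fix an admissible word $W$ of $k$ states. Let $U$ be a word of $n$ states, and let $V$ be a possibly empty word with $UWV$ admissible. Since $L_\phi^*m=m$,
\[
m[UWV]=\int_{[WV]}e^{\phi_n(Uy)}\,dm(y).
\]
The integrand varies by a factor of at most $e^{\delta_k(\phi)}$ on $[W]$. So $m[UWV]/m[WV]$ and $m[UW]/m[W]$ agree up to this factor.

Cut each orbit at its visits to $[W]$. Given $[W]$, the pieces before the origin are determined by the negative coordinates, and the others by the non-negative ones. Hence the pieces form a $\delta_k(\phi)$-independent process. By conservativity the orbit of $[W]$ is the tower over this process, so it is ergodic. The orbits of any two cylinders meet in positive measure, because the graph is strongly connected. So the orbit of $[W]$ is the whole space. Now let $k\to\infty$. A height function changes only the lengths of the letters.
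\end{proof}

Taking $k=1$ shows that the two definitions of the period agree, and that a regular Walters system is regular as an almost renewal system. We will prove Theorem \ref{main} for all almost renewal systems. The main case is the following.

\begin{theorem}\label{reduced}
If $X$ and $Y$ are similar, aperiodic and almost renewal, then $X\times\B\cong Y\times\B$.
\end{theorem}

This implies part (1) of Theorem \ref{main}. Necessity follows from Lemma \ref{period}. For sufficiency, let $d$ be the common period, let $Z$ be a common ergodic extension, and let $\chi_X,\chi_Y$ be the $\Z/d\Z$-valued functions of Lemma \ref{period}. Their difference is invariant on $Z$, so after adding a constant we have $\chi_X=\chi_Y$. Let $X_0,Y_0,Z_0$ be the sets $\{\chi=0\}$ with the transformation $T^d$. Then $Z_0$ is a common ergodic extension of $X_0$ and $Y_0$. These two systems are aperiodic and almost renewal: translate any presentation so that its base lies in $\{\chi=0\}$, and divide the lengths by $d$. Finally, $X\times\B$ and $Y\times\B$ are the towers of constant height $d$ over $X_0\times\B$ and $Y_0\times\B$.

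\section{Some consequences of near independence}\label{lemmas}

In this section $(x_k)$ is $\eps$-independent and $P$ is the law of $x_0$. We write $\|\cdot\|$ for the total variation distance.

\begin{lemma}[Resampling]\label{resample}
Let $\pi$ be a function on the alphabet, and put $\omega_k=\pi(x_k)$. Then
\begin{equation}\label{doeblin}
\mu(x_0=\cdot\,|\,x_{<0},\omega)\ge e^{-4\eps}P(\,\cdot\,|\,\omega_0).
\end{equation}
There is a stationary coupling of $x$ with a process $x'$ such that, given $\omega$, the $x'_k$ are independent with laws $P(\,\cdot\,|\,\omega_k)$, and each differs from $x_k$ with conditional probability at most $4\eps$.
\end{lemma}

\begin{proof}
The density of $\mu$ with respect to the product of the laws of $x_{<0}$, $x_0$ and $x_{>0}$ lies between $e^{-2\eps}$ and $e^{2\eps}$. So the law of $x_0$ given $\omega_0$ and all other letters is at least $e^{-4\eps}P(\,\cdot\,|\,\omega_0)$. Averaging gives \eqref{doeblin}.

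Independently for each $k$, put $x_k'=x_k$ with probability
\[
e^{-4\eps}P(x_k\,|\,\omega_k)\big/\mu(x_k\,|\,x_{<k},\omega),
\]
and otherwise sample $x_k'$ from $P(\,\cdot\,|\,\omega_k)$. Given $\omega$, $x_{<k}$ and $x'_{<k}$, the first alternative has probability $e^{-4\eps}$, and $x_k'$ has law $P(\,\cdot\,|\,\omega_k)$.
\end{proof}

\begin{lemma}[Smoothing]\label{smooth}
Suppose the period is one, and let $f_p$ be the law of the length of a letter after $p$-thinning. Then $\|f_p-f_p(\cdot-1)\|\to0$ as $p\to0$.
\end{lemma}

\begin{proof}
The measure $f_p$ is the law of $\sum_{0\le k<G}\ell(x_k)$, where $G$ is an independent geometric variable of mean $1/p$. Choose words $U,V$ of positive probability with $\ell(V)=\ell(U)+1$. Let $|U|,|V|$ be their numbers of letters.

Take an independent past and future with laws $\mu^-$ and $\mu^+$. Insert $U$ between them, and index the sequence so that $U$ starts at a uniformly random place in $\{0,\dots,r-1\}$. For $r=1$ the resulting law is absolutely continuous with respect to $\mu$. By the mean ergodic theorem in $L^1$, it tends to $\mu$ in total variation as $r\to\infty$. Do the same with $V$, using the same past, future and place.

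If $G\ge r+|U|$, the first $G+|V|-|U|$ letters of the second sequence are longer, by exactly one, than the first $G$ letters of the first sequence. For fixed $r$ and $p\to0$, this condition holds with probability tending to one, and the distance between the laws of $G$ and $G+|V|-|U|$ tends to zero. Now let $r\to\infty$.
\end{proof}

A \emph{random tiling} $\xi$ on a system is an equivariant map to tilings such that $\{0\text{ is a cut}\}$ has finite measure. Its distribution is a tower. The \emph{intensity} $\iota$ of an equivariant family of intervals is the integral of the number of its members that start at the origin, and similarly for points. Thus $\iota(\xi)$ is the measure of the base. We write $\xi\sd\xi'$ for the family of labelled tiles that belong to just one of $\xi$ and $\xi'$.

An \emph{$L$-matching} of $\xi$ and $\eta$ is an equivariant bijection from some of the cuts of $\xi$ to some of the cuts of $\eta$ which moves no point by more than $L$. Its \emph{defect} is the total intensity of the unmatched cuts.

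We pass freely to extensions, which need not be ergodic. We do so by adding independent randomness, and by gluing two extensions of one system relatively independently over it.

\begin{lemma}[Matching]\label{match}
Let $X$ and $Y$ be similar towers over $\eps$-independent processes, with bases $A$ and $B$ of equal measure. Let $(Z,\lambda)$ be any common extension, and let $\delta>0$. Then for some $L$ the two tilings have an $L$-matching of defect less than $\delta$, on an extension of $Z$.
\end{lemma}

\begin{proof}
The first part is Aaronson's law of large numbers \cite[Section 3.3]{A97}. Normalize the bases to have measure one. Put $N_n^A=\sum_{i<n}1_A\circ T^i$, $u_i=m(A\cap T^{-i}A)$ and $a_n=\sum_{i<n}u_i$, so that $a_n\to\infty$. For $i\le j$,
\[
m(A\cap T^{-i}A\cap T^{-j}A)\le e^\eps u_iu_{j-i}.
\]
Hence $N_n^A/a_n$ is bounded in $L^2(A)$. Any weak limit is invariant under the induced map and has integral one, so it equals one. By Mazur's lemma there are finite convex combinations
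\[
\mathcal L_k^A=\sum_{n\ge k}c_{kn}N_n^A/a_n
\]
which tend to one a.e.\ on $A$, and therefore a.e.\ on $X$. Define $\mathcal L_k^B$ with the same $c_{kn}$ and $a_n$. In a common ergodic extension, Hopf's ratio theorem gives $N_n^B/N_n^A\to1$. So $\mathcal L_k^B\to1$ a.e.\ on $Y$.

On $Z$, Hopf's theorem gives $N_n^B/N_n^A\to\chi$, where $\lambda(B\cap E)=\int_{A\cap E}\chi\,d\lambda$ for every invariant set $E$. But $\chi=\lim\mathcal L_k^B/\mathcal L_k^A=1$. So $1_A-1_B$ annihilates all bounded invariant functions. By the Hahn--Banach theorem it is an $L^1$-limit of coboundaries. Hence
\[
L^{-1}\|N_L^A-N_L^B\|_{L^1(\lambda)}\longrightarrow0 .
\]
Divide $\Z$ into intervals of length $L$ with a uniformly random phase, and match as many cuts as possible inside each interval. The defect is the quantity just displayed.
\end{proof}

\section{The copying theorem}\label{copying}

For random tilings $\xi$ and $\xi'$, let $\bar d(\xi,\xi')$ be the infimum of $\iota(\xi\sd\xi')$ over all common extensions of their distributions. It is infinite if there are none. Gluing gives the triangle inequality. Let $\tau_\xi$ be the labelled tile of $\xi$ that covers the origin. We add to the alphabet a dummy letter of each length. In this section the constants in $O(\cdot)$ are absolute.

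\begin{theorem}[Copying]\label{copy}
Let $0<\eps<1$, $L\in\N$ and $K=\lceil L/\eps\rceil$. Let $\xi$ and $\eta$ be random tilings of intensity one on a system $(Z,\lambda)$, both with $\eps$-independent letters. Suppose that they have an $L$-matching of defect at most $\eps$, and that the law $f$ of the length of a letter of $\xi$ satisfies
\[
\|f-f(\cdot-1)\|\le\eps/K .
\]
Let $Y$ be the tower of $\eta$. Then there are a random tiling $\xi_1$ on an extension of $Z$ and a random tiling $\zeta$ on $Y\times\B$ such that
\begin{enumerate}
\item $\iota(\xi\sd\xi_1)=O(\eps)$;
\item $(\tau_{\xi_1},\tau_\eta)$ and $(\tau_\zeta,\tau_\eta)$ have the same distribution;
\item $\bar d(\zeta,\xi)=O(\sqrt\eps)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Put $n=\lceil\eps^{-1/2}\rceil$. Let $P$ be the law of a letter of $\xi$, and let $Q$ be the law of $n$ consecutive letters. Write $P_t$ and $Q_t$ for these laws conditioned on length $t$. If $f(t)=0$, let $P_t$ be the point mass at the dummy letter. Since $Q\ge e^{-n\eps}P^{\otimes n}$, we have $\|Q-P^{\otimes n}\|\le n\eps$.

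The \emph{shaken} version $\Sh\xi'$ of a random tiling $\xi'$ is defined as follows. Move each cut to the right by an independent uniform element of $\{1,\dots,K\}$. The set of points obtained is the new set of cuts. Attach to every finite interval $I\subset\Z$ an independent letter $y_I$ of law $P_{|I|}$, and use these letters to label the new tiles. Only the cuts of $\xi'$ enter this definition, so it also applies to $\eta$.

We will use the following remark twice. An interval $[s,t)$ of one tiling is an interval of another unless $[s,t]$ contains a cut of just one of them. So the intensity of the intervals that are not shared is at most four times that of the cuts that are not shared.

\begin{claim}\label{c1}
If $\xi'$ and $\xi''$ have intensity $O(1)$ and an $L$-matching of defect $O(\eps)$, then $\bar d(\Sh\xi',\Sh\xi'')=O(\eps)$.
\end{claim}

\begin{proof}
Independently for each matched pair, couple the two displacements so that the cuts land at the same point with probability at least $1-L/K$. The new cuts that are not shared have intensity $O(\eps)$. Use the same letters $y_I$ for both tilings.
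\end{proof}

A \emph{frame} is a random partition $\Gamma$ of $\Z$ into intervals marked good or bad, with two properties. The bad intervals have intensity at most $\eps$. For each $t$, the good intervals of length $t$ have intensity at most $Q(\ell=t)/n$. The \emph{filled} frame $\Fi\Gamma$ is the tiling obtained by putting an independent word of law $Q_{|I|}$ in each good interval $I$, and one dummy tile in each bad interval.

\begin{claim}\label{c2}
For every frame, $\bar d(\Fi\Gamma,\Sh\Fi\Gamma)=O(\sqrt\eps)$.
\end{claim}

\begin{proof}
First take a single word $w$ of law $Q$, and let $t$ be its length. Displace its $n-1$ interior cuts as above, keep its two endpoints fixed, and relabel with the $y_I$. Call the result $w'$. If one of the $n$ new lengths is not positive, let $w'$ be a failure symbol.

Each length is changed by at most $K$, by an amount independent of $w$. If $w$ had law $P^{\otimes n}$, the law of the new lengths would therefore be within $nK\cdot\eps/K$ of $f^{\otimes n}$. Hence the laws of $(t,w')$ and $(t,w)$ are within $3n\eps$ of each other. They have the same first marginal. So we can sample a word $w''$, given $(t,w')$, whose law given $t$ is $Q_t$ and which differs from $w'$ with probability at most $3n\eps$.

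Do this in every good interval of $\Gamma$, using the words of $\Fi\Gamma$ and the displacements and letters that define $\Sh\Fi\Gamma$. Given $\Gamma$, the constructions in different intervals are independent. So the words $w''$, with dummy tiles in the bad intervals, form another copy of $\Fi\Gamma$. By the definition of a frame, the good intervals with $w'\ne w''$ have intensity at most $3\eps$.

Compare this copy with $\Sh\Fi\Gamma$. A cut that is not shared comes from an endpoint of $\Gamma$ or from an interval with $w'\ne w''$. Such cuts have intensity $O(1/n+n\eps)$. A shared interval has the same label in both tilings, unless it is bad or lies in an interval with $w'\neq w''$. The total is $O(1/n+n\eps)=O(\sqrt\eps)$.
\end{proof}

\subsection*{Approximation by a filled frame}
Group the tiles of $\xi$ into consecutive $n$-tuples with a uniformly random phase. The resulting intervals, all marked good, form a frame $\Gamma_0$. Apply Lemma \ref{resample} to the process of $n$-tuples, with $\pi$ the length. This gives a copy $\xi_0$ of $\Fi\Gamma_0$ with $\iota(\xi\sd\xi_0)\le8\eps$.

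\subsection*{Blocks}
Let $R$ be a large integer and let $\theta>0$ be small. We will choose $R$ first. Keep each cut of $\eta$ independently with probability $\theta$, and call the intervals between kept cuts \emph{blocks}. Let $\PP$ be the measure conditioned on a block starting at the origin. In that block, let $I_1,\dots,I_N$ be the intervals of $\Gamma_0$ which it contains, and let $w=(w_1,\dots,w_N)$ be the words of $\xi_0$ in them. The \emph{skeleton} $\mathfrak s$ consists of the length of the block and of $I_1,\dots,I_N$. Call the skeleton and the block \emph{proper} if $1\le N\le R/\theta$ and the two leftover pieces at the ends of the block have length at most $R$.

\begin{claim}\label{c3}
$\displaystyle\lim_{R\to\infty}\limsup_{\theta\to0}\ \theta\,\EE[N;\ \mathfrak s\text{ is not proper}]=0$.
\end{claim}

\begin{proof}
Under $\PP$, everything except the $\theta$-coins has the law of $\lambda$ restricted to $\{0\text{ is a cut of }\eta\}$. So the probability that $\Gamma_0$ has no endpoint in $[0,R]$ is independent of $\theta$ and tends to zero as $R\to\infty$. The same holds at the right end of the block, since $\PP$ is invariant under moving the origin to the next block. The block has length at most $2R$ with probability at most $2R\theta$. Also $\theta\,\EE N\le1/n$, so $\PP(N>R/\theta)\le1/R$. Thus the probability of an improper skeleton tends to zero in the stated limit.

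It remains to see that $\theta N$ is uniformly integrable. Let $N_k$ be the number of endpoints of $\Gamma_0$ in the $k$th tile of $\eta$. These variables are identically distributed and integrable, and $N\le\sum_{k<G}N_k$ with $G$ independent and geometric of mean $1/\theta$. Truncate the $N_k$ at a large constant. After multiplication by $\theta$, the truncated sum is bounded in $L^2$ and the remainder has small mean.
\end{proof}

Put $Q_{\mathfrak s}=\prod_jQ_{|I_j|}$. The next claim says that the skeleton reveals little about the words.

\begin{claim}\label{c4}
Fix $R$. For each proper skeleton one can couple $w$ with a sample $\tilde w$ of $Q_{\mathfrak s}$ so that, as $\theta\to0$,
\[
\theta\,\EE\bigl[\#\{j:w_j\ne\tilde w_j\};\ \mathfrak s\text{ is proper}\bigr]\longrightarrow0 .
\]
\end{claim}

\begin{proof}
Let $q(\mathfrak s)$ be the probability that $N$ consecutive $n$-tuples of letters of $\xi$ have lengths $|I_1|,\dots,|I_N|$. The event that $I_1,\dots,I_N$ belong to $\Gamma_0$ and carry the words $w$ has $\lambda$-measure $q(\mathfrak s)Q_{\mathfrak s}(w)/n$. It does not involve the coins, so its $\PP$-probability is no larger. Hence
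\[
\PP(w\,|\,\mathfrak s)\le\frac{q(\mathfrak s)}{\PP(\mathfrak s)}\,Q_{\mathfrak s}(w).
\]
The sum of $q(\mathfrak s)$ over proper skeletons is at most $(R+1)^2R/\theta$. Let $D_{\mathfrak s}$ be the relative entropy of $\PP(\,\cdot\,|\,\mathfrak s)$ with respect to $Q_{\mathfrak s}$. By Jensen's inequality,
\[
\EE[D_{\mathfrak s};\ \mathfrak s\text{ is proper}]\le\log\bigl(1+(R+1)^2R/\theta\bigr).
\]
Marton's inequality \cite{Ma} states that a measure of relative entropy $D$ with respect to a product measure on $N$ coordinates can be coupled with it so that, on average, at most $\sqrt{ND/2}$ coordinates differ. So the quantity in the claim is at most $\bigl(R\theta\log(1+(R+1)^2R/\theta)\bigr)^{1/2}$.
\end{proof}

Define a marked partition $\Gamma_1$ block by block. In a proper block the $I_j$ are good, and the leftover pieces, if non-empty, are bad. An improper block is one bad interval. Apply the coupling of Claim \ref{c4} separately in each proper block. Let $\xi_1$ have the words $\tilde w_j$ in the good intervals and dummy tiles in the bad ones.

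The bad intervals have intensity at most $2\theta$. The intervals of $\Gamma_0$ that lie in no block have intensity at most $\theta$. By Claims \ref{c3} and \ref{c4} we can fix $R$, and then $\theta\le\eps/(2L)$, so that $\iota(\xi_0\sd\xi_1)\le\eps$. This proves (1), and $\Gamma_1$ is a frame.

The matched pairs of cuts of $\xi$ and $\eta$ that lie in different blocks have intensity at most $2L\theta\le\eps$. So if we choose a largest $L$-matching of $\xi_1$ and $\eta$ inside each block, the defect is $O(\eps)$.

\subsection*{The copy}
For a block, let $v$ be its word of $\eta$-letters. Let $u$ record the restrictions of $\Gamma_1$ and $\xi_1$ to the block, relative to its left endpoint. Let $\pi(u)$ record only the restriction of $\Gamma_1$. By construction, given $\pi(u)$, the words in the good intervals $I$ are independent with laws $Q_{|I|}$.

Now work on $Y\times\B$. Divide $\eta$ into blocks with $\theta$-coins. Independently for each block, with word $v_k$, sample $u_k$ from $\PP(u\in\cdot\,|\,v=v_k)$. Together the $u_k$ define a marked partition $\Gamma_2$ and a tiling $\zeta$.

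The intensity of the blocks and the law of a single pair $(u,v)$ are the same as before. This proves (2). It also shows that $\Gamma_2$ is a frame, and that $\zeta$ and $\eta$ have an $L$-matching of defect $O(\eps)$.

The process $(v_k)$ is $\eps$-independent, hence so is $(u_k)$. Apply Lemma \ref{resample} to $(u_k)$ and $\pi$. The resampled blocks form a copy $\zeta'$ of $\Fi\Gamma_2$. The number of tiles in a block is determined by $\pi(u)$, so $\iota(\zeta\sd\zeta')\le8\eps\,\iota(\zeta)=O(\eps)$.

Each of $\xi_0$ and $\zeta'$ has an $L$-matching with $\eta$ of defect $O(\eps)$. By Claims \ref{c1} and \ref{c2}, consecutive terms of the sequence
\[
\xi,\quad\xi_0,\quad\Sh\xi_0,\quad\Sh\eta,\quad\Sh\zeta',\quad\zeta',\quad\zeta
\]
are at $\bar d$-distance $O(\sqrt\eps)$. This proves (3).
\end{proof}

\section{Ornstein theory}\label{ornstein}

A \emph{joining} of two systems is an invariant measure on their product with the given marginals. We regard subsets of either system as subsets of the product.

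\begin{proposition}\label{dense}
Let $X,Y$ be as in Theorem \ref{reduced}, and let $\lambda$ be a joining of them. Let $C_i\subset X$ and $D_i\subset Y$ be finitely many sets of finite measure, and let $\delta>0$. There are a joining $\lambda'$ of $X$ and $Y\times\B$ and sets $E_i\subset Y\times\B$ with
\[
|\lambda'(C_i\cap D_i)-\lambda(C_i\cap D_i)|<\delta,\qquad\lambda'(C_i\sd E_i)<\delta .
\]
\end{proposition}

\begin{proof}
We may assume $\delta<1$, and it is enough to obtain errors $O(\delta)$. We make the following choices, in order.
\begin{itemize}
\item A number $M$ with $2(m(C_i)+1)^2<M\delta$ for all $i$.
\item A number $\eps\in(0,1)$ with $M\sqrt\eps<\delta$.
\item $\eps$-presentations of $X$ and $Y$. We thin one of them with independent coins so that both have the same intensity $c$. The two towers are still similar, because the product of a common ergodic extension with $\B$ is ergodic.
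\item An $L$-matching of the two tilings, on an extension of $\lambda$, with defect at most $\eps c$. It exists by Lemma \ref{match}.
\item A small $p>0$.
\end{itemize}
Toss one $p$-coin for each matched pair of cuts and one for each unmatched cut. This produces $p$-thinnings $\xi$ and $\eta$ of the two tilings, of intensity $pc$, with an $L$-matching of defect at most $\eps pc$. For small $p$, Lemma \ref{smooth} shows that Theorem \ref{copy} applies, with the measure divided by $pc$.

We claim that for small $p$ each $C_i$ differs in measure by $O(\delta)$ from a set $\{\tau_\xi\in\mathcal C_i\}$, where $\mathcal C_i$ is a set of tiles covering the origin which has at most $M/(pc)$ members with any given label.

First approximate $C_i$ within $\delta$ by a finite union $C$ of sets obtained by prescribing, before the $p$-thinning, the tile at the origin and $k$ tiles on each side of it. Remove the points at which one of the $2k$ cuts between these tiles is kept. They have measure at most $2kp\,m(C)$, and the remaining set is determined by $\tau_\xi$. For a random letter of $\xi$, let $N$ be the number of positions of the origin in that letter which belong to the remaining set. Then $N$ is at most an ergodic sum, of independent geometric length with mean $1/p$, of a bounded function with mean $m(C)/c$. So
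\[
\limsup_{p\to0}\EE(pcN)^2\le2m(C)^2 .
\]
Discarding the letters with $pcN>M$ removes measure at most $\EE(pcN)^2/M<\delta$. This proves the claim. In the same way, $D_i$ differs by $O(\delta)$ from a set $\{\tau_\eta\in\mathcal D_i\}$.

For any two random tilings $\xi',\xi''$ on one system, the sets $\{\tau_{\xi'}\in\mathcal C_i\}$ and $\{\tau_{\xi''}\in\mathcal C_i\}$ differ in measure by at most
\begin{equation}\label{weight}
\frac{M}{pc}\,\iota(\xi'\sd\xi'').
\end{equation}

Let $\xi_1$ and $\zeta$ be given by Theorem \ref{copy}. Both $\eta$ and $\zeta$ are obtained from $Y$ by independent randomization, so we can realize them together on $Y\times\B$. Put $E_i=\{\tau_\zeta\in\mathcal C_i\}$. By (3), $\zeta$ can be joined to a copy $\xi^*$ of $\xi$ with $\iota(\zeta\sd\xi^*)=O(pc\sqrt\eps)$. Glue this joining to $Y\times\B$ over $\zeta$, and project $\xi^*$ to $X$. This defines $\lambda'$.

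By \eqref{weight}, $\lambda'(C_i\sd E_i)=O(\delta)$. By (1), (2) and \eqref{weight}, up to errors $O(\delta)$,
\[
\lambda'(C_i\cap D_i)\approx\lambda'(\tau_\zeta\in\mathcal C_i,\ \tau_\eta\in\mathcal D_i)
=\lambda(\tau_{\xi_1}\in\mathcal C_i,\ \tau_\eta\in\mathcal D_i)\approx\lambda(C_i\cap D_i).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{reduced}]
Put $\hat X=X\times\B$ and $\hat Y=Y\times\B$. Let $\mathcal J$ be the set of their joinings, which is non-empty by similarity. Give it the weakest topology in which $\lambda(C\cap D)$ is continuous for all $C\subset\hat X$ and $D\subset\hat Y$ of finite measure.

The invariant measures whose marginals are at most the given ones form a compact metrizable space. Indeed, they correspond to a weakly closed set of positive contractions $L^2(\hat X)\to L^2(\hat Y)$. Let $C_j$ and $D_j$ be increasing exhausting sequences of sets of finite measure. Then $\mathcal J$ is cut out by the $G_\delta$ conditions
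\[
\sup_k\lambda(C_j\cap D_k)=m(C_j),\qquad\sup_k\lambda(C_k\cap D_j)=m(D_j).
\]
So $\mathcal J$ is a Polish space.

For $C\subset\hat X$ of finite measure and $\delta>0$, let $\mathcal U(C,\delta)$ be the set of $\lambda\in\mathcal J$ with $\lambda(C\sd E)<\delta$ for some $E\subset\hat Y$. It is open, because $\lambda(C\sd E)=m(C)+m(E)-2\lambda(C\cap E)$.

It is also dense. Let $X^{(k)}$ and $Y^{(k)}$ be the factors which keep only the first $k$ binary digits of each coordinate of $\B$. They are similar, aperiodic and almost renewal. The remaining digits give $\hat X=X^{(k)}\times\B$ and $\hat Y=Y^{(k)}\times\B$. Given $\lambda$ and a basic neighborhood of it, approximate $C$ and the sets defining the neighborhood by subsets of $X^{(k)}$ and $Y^{(k)}$. Apply Proposition \ref{dense} to these two factors, and multiply the resulting joining by an independent copy of $\B$. This gives a point of $\mathcal U(C,\delta)$ in the neighborhood.

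The same holds with $\hat X$ and $\hat Y$ exchanged. Let $C$ run through countable dense families and let $\delta=1/j$. By Baire's theorem, some joining lies in all these open sets. Under it the $\sigma$-algebras of $\hat X$ and $\hat Y$ coincide, so it is the graph of an isomorphism.
\end{proof}

It remains to remove the factor $\B$. An ergodic probability preserving system is \emph{relatively Bernoulli} over a factor $\mathcal H$ if it is isomorphic, over $\mathcal H$, to the product of $\mathcal H$ and a Bernoulli shift. The entropy of this shift is the relative entropy, which may be zero or infinite. By Ornstein's theorem \cite{O}, two such extensions with the same relative entropy are isomorphic over $\mathcal H$. We use two results of Thouvenot \cite{T1,T2}. For general factors and infinite entropy see \cite{Ki,Li,DP}.

\begin{fact}\label{f1}
Suppose the system is generated by $\mathcal H$ and a stationary process $(x_k)$ with countably many values. Suppose that the mean total variation distance between the conditional law of $(x_{<0},x_{\ge n})$ given $\mathcal H$ and the product of its two marginals tends to zero. Then the system is relatively Bernoulli over $\mathcal H$.
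\end{fact}

\begin{fact}\label{f2}
If a system is relatively Bernoulli over $\mathcal H$, then so is every factor that contains $\mathcal H$.
\end{fact}

Given a presentation of $X$ with base $A$, its \emph{cut factor} $R$ is obtained by forgetting the labels. Thus $R_A$ is the process of lengths. An isomorphism of induced systems over $R_A$ preserves return times, so it extends to the towers.

\begin{lemma}\label{relB}
For every presentation, $X_A$ is relatively Bernoulli over $R_A$. The relative entropy is infinite if $H(x_0\,|\,\ell)=\infty$. Moreover $h(X)>0$, and $h(X)<\infty$ if and only if $H(x_0)<\infty$.
\end{lemma}

\begin{proof}
Let $\mu_\omega$ be the law of the letters given the sequence $\omega$ of all lengths. When the sequence is split at any place, $\mu_\omega$ is within a factor $e^{2\eps}$ of a product measure. Hence it is within a factor $e^{6\eps}$ of the product of its own marginals.

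If $E$ is an event in the future tail, then $\mu_\omega(E\,|\,x_{<n})\ge e^{-6\eps}\mu_\omega(E)$ for every $n$. By martingale convergence, $\mu_\omega(E)$ is zero or one. The density of $(x_{<0},x_{\ge n})$ with respect to the product of its marginals is, for fixed $x_{<0}$, a bounded reverse martingale in $n$. The tail is trivial, so this density tends to one. Fact \ref{f1} applies.

By \eqref{doeblin} and the concavity of entropy, applied to finite quotients of the alphabet, the relative entropy is at least $e^{-4\eps}H(x_0\,|\,\ell)$. With $\pi$ constant, the same argument gives $e^{-4\eps}H(x_0)\le h(X_A)\le H(x_0)$.
\end{proof}

\begin{lemma}\label{small}
If $h(X)<\infty$, there are presentations with $m(A)$ and $h(R)$ arbitrarily small.
\end{lemma}

\begin{proof}
Start with an $\eps$-presentation with base measure $a$ and letter law $P$. Fix a letter of probability $q$, and keep only the cuts that follow this letter. This gives a $2\eps$-presentation with base measure $aq$ and infinitely many letters. Doing this once, we may assume that the original alphabet is infinite, so that $q$ can be taken arbitrarily small.

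The length of a new letter is determined by the number of times each old letter $b$ occurs in it. By Kac's formula this number has mean $P(b)/q$. A non-negative integer variable of mean $t$ has entropy at most $\Psi(t)=(1+t)\log(1+t)-t\log t$. So the new cut factor satisfies
\[
h(R)\le a\sum_bq\,\Psi\bigl(P(b)/q\bigr).
\]
Each term decreases to zero with $q$ and is at most $\Psi(P(b))$. These bounds are summable because $H(x_0)<\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}, part (2)]
Necessity is clear. Let $X$ and $Y$ be regular and similar, with the same period and the same entropy $h$. By part (1), we may identify $X\times\B$ with $Y\times\B$.

Suppose $h=\infty$. In a presentation satisfying \eqref{regular} we have $H(x_0)=\infty$, and therefore $H(x_0\,|\,\ell)=\infty$. By Lemma \ref{relB},
\[
X_A\cong R_A\times\B\cong R_A\times\B\times\B\cong(X\times\B)_A
\]
over $R_A$. So $X\cong X\times\B$. Likewise $Y\cong Y\times\B$, and we are done.

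Suppose $h<\infty$. Take presentations of $X$ and $Y$ with bases $A,B$ and cut factors $R,R'$. Let $W$ be the factor of $X\times\B$ generated by $R$ and $R'$. After translating one presentation, $C=A\cap B$ has positive measure.

The factor generated by $A$ and $C$ has entropy at most $h(R)+m(A)\log2$, as one sees by inducing on $A$. The analogous bound holds for $B$ and $C$. Induced on $C$, these two factors generate $W_C$. Hence
\[
h(W)\le h(R)+h(R')+(m(A)+m(B))\log2 .
\]
By Lemma \ref{small} we may assume that $t:=h-h(W)$ is positive.

Let $W^A$ be $W$ with i.i.d.\ marks of entropy $t/m(A)$ attached to the visits to $A$. Define $W^B$ in the same way. By Lemma \ref{relB}, $(X\times\B)_A$ is relatively Bernoulli over $R_A$. By Fact \ref{f2} so is $W_A$, and hence so is $(W^A)_A$. The last system has the same entropy as $X_A$. Therefore $W^A\cong X$, and in the same way $W^B\cong Y$.

Finally, induce $W^A$ and $W^B$ on $A\cup B$. In both systems the marks are conditionally independent given $W_{A\cup B}$, and the relative entropy is $t/m(A\cup B)$. By Fact \ref{f1} the two are isomorphic over $W_{A\cup B}$. So $W^A\cong W^B$.
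\end{proof}

\section{Similarity}\label{similarity}

Let $\mathcal W$ be the Banach algebra of power series with absolutely summable coefficients, with norm $\|\cdot\|_1$. In the next proposition, primes do not denote derivatives.

\begin{proposition}\label{wiener}
Let $X$ and $X'$ be towers over i.i.d.\ processes, with the same period and with base measures $a$ and $a'$. Let $F$ and $F'$ be the generating functions of the lengths. If $c=(1-F')/(1-F)$ belongs to $\mathcal W$ and $c(1)=a/a'$, then $X$ and $X'$ are similar.
\end{proposition}

\begin{proof}
Dividing the lengths by the period, we may assume that it is one. Thin $X$ with probability $p$, and thin $X'$ with probability $p'=pa/a'$. The new generating functions satisfy $1/(1-F_p)=1-p+p/(1-F)$, and similarly for $F'_{p'}$. Therefore
\[
e:=\frac{1-F'_{p'}}{1-F_p}-1=(p'-p)(1-F'_{p'})+\Bigl(\frac{c}{c(1)}-1\Bigr)\bigl(p'+(1-p')F'_{p'}\bigr).
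\]
The coefficients of $c/c(1)-1$ sum to zero. So $e(1)=0$, and $\|e\|_1\to0$ as $p\to0$ by Lemma \ref{smooth}. Fix $p$ with $\|e\|_1\le1/2$, and let $f,f'$ be the two thinned laws of the lengths.

We run a two-sided version of the filling scheme \cite{Ro}. Put $d_0=d_0'=1$, and for $n\ge1$ put
\begin{gather*}
b_n=\sum_{k<n}d_kf_{n-k},\qquad b_n'=\sum_{k<n}d'_kf'_{n-k},\qquad g_n=\min(b_n,b_n'),\\
d_n=b_n-g_n,\qquad d_n'=b_n'-g_n .
\end{gather*}
The generating functions satisfy $D(1-F_p)=1-\sum g_nz^n=D'(1-F'_{p'})$. Hence $D-D'=eD'$. Since $d_kd_k'=0$ for $k\ge1$,
\[
\sum_{k=1}^n(d_k+d_k')=\sum_{k=1}^n|d_k-d_k'|\le\frac12\Bigl(1+\sum_{k=1}^nd_k'\Bigr).
\]
So $D(1)$ and $D'(1)$ are finite. They are equal because $e(1)=0$.

Lay down independent letters of the thinned $X$, starting at the origin. On reaching total length $n$, stop with probability $g_n/b_n$. By induction, length $n$ is reached with probability $b_n$. So the expected number of letters is $D(1)$, and the stopped word has length $n$ with probability $g_n$. The same holds for $X'$. Couple the two stopped words to have equal length, and form the tower over an i.i.d.\ sequence of such pairs, with base measure $pa/D(1)$. This tower is ergodic.

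A concatenation of independent stopped i.i.d.\ sequences is again i.i.d. So the first coordinates give a tiling of intensity $pa$ whose letters are those of the thinned $X$. The second coordinates give the thinned $X'$, of intensity $pa=p'a'$. Thus we have a common ergodic extension.
\end{proof}

\subsection*{Random walks}
\begin{proof}[Proof of Theorem \ref{walks}]
Let $f_n$ be the probability that the first return to the origin is at time $n$. Every excursion of length $n$ has probability at most $e^{-\beta n}$, for some $\beta>0$. Hence
\[
H(x_0\,|\,\ell)\ge\sum_nf_n(\beta n+\log f_n)^+ .
\]
This is infinite, since $\sum nf_n=\infty$ and the terms with $f_n<e^{-\beta n/2}$ contribute only a finite amount to that sum. So both walks are regular and have infinite entropy. By Theorem \ref{main} it remains to prove similarity.

Let $d$ be the period. Observed every $d$ steps, the walk is a centered walk on a subgroup of index $d$, which we identify with $\Z^D$. Let $\zeta$ be its step and $\varphi$ its characteristic function. Then $|\varphi(\theta)|<1$ for non-zero $\theta\in[-\pi,\pi]^D$. Integrals in $\theta$ are over this cube, with normalized measure. Put
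\[
\psi=1-\varphi,\qquad\Delta=1-z\varphi(\theta),\qquad U(z)=\int\frac{d\theta}{\Delta}=\frac1{1-F(z)},
\]
where $F$ is the generating function of the first return time. Let $V=(1-z)^{-1/2}$ if $D=1$, and $V=3-\log(1-z)$ if $D=2$. We show that the derivative of $G=U/V$ lies in the Hardy space $H^1$.

This suffices. By Hardy's inequality, $G\in\mathcal W$. It has no zero $z\ne1$ in the closed disc, because $|U|\ge1/2$. Also $G(1)>0$, by the local limit theorem. By Wiener's lemma $1/G\in\mathcal W$. So the ratio of the functions $U$ of the two walks lies in $\mathcal W$ and is positive at $1$. Proposition \ref{wiener} applies after one measure is rescaled.

Write $s=|1-z|$. We have $|\Delta|\ge1-|\varphi|\ge c|\theta|^2$ and $|\Delta|\ge s-C|\theta|^2$. Hence $|\Delta|\ge c(s+|\theta|^2)$. Put $\rho(\theta)=|\tfrac12\theta\cdot\nabla\psi-\psi|$. Since the mean is zero, $\psi=\EE\,k(\theta\cdot\zeta)$ with $k(y)=1+iy-e^{iy}$. We have $|\frac12yk'(y)-k(y)|\le C\min(|y|^3,|y|)$. Therefore
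\begin{equation}\label{moment}
\int\frac{\rho(\theta)}{|\theta|^{D+2}}\,d\theta\le C\,\EE\int_0^\infty\min(r^3|\zeta|^3,r|\zeta|)\,\frac{dr}{r^3}=2C\,\EE|\zeta|^2<\infty .
\end{equation}
Combine the identity $U-(1-z)U'=\int\psi\Delta^{-2}d\theta$ with the divergence theorem for the field $\theta/\Delta$. This gives
\begin{equation}\label{parts}
E(z):=(1-z)U'-\Bigl(1-\frac D2\Bigr)U=b(z)+\int\frac{\frac z2\,\theta\cdot\nabla\psi-\psi}{\Delta^2}\,d\theta,
\end{equation}
where the boundary term $b$ and its derivative are bounded in the disc. The numerator is at most $\rho(\theta)+Cs|\theta|^2$ in modulus. Note that for $z=re^{it}$ with $|t|\le\pi$ we have $s\ge c(|t|+1-r)$.

If $D=1$, then $G'=(1-z)^{-1/2}E$. So, uniformly in $r$,
\[
\int|G'(re^{it})|\,dt\le C+C\iint\frac{\rho(\theta)}{|t|^{1/2}(|t|+\theta^2)^2}\,dt\,d\theta\le C+C\int\frac{\rho(\theta)}{|\theta|^3}\,d\theta,
\]
which is finite by \eqref{moment}.

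If $D=2$, put $l(s)=3-\log s$, so that $l(s)\le|V|\le Cl(s)$. Differentiating \eqref{parts} gives
\[
|E'(z)|\le\mathcal E(s):=Cl(s)+C\int\frac{\rho(\theta)}{(s+|\theta|^2)^3}\,d\theta .
\]
The function $\mathcal E$ is decreasing, and $\int_0^2\mathcal E<\infty$ by \eqref{moment}. We have
\[
G'=\frac{EV-U}{(1-z)V^2},\qquad(EV-U)'=E'V .
\]
Integrate the second identity along the radius from $0$ to $re^{it}$. Since $s\,l(s)^2$ is increasing on $(0,2]$, we get, with $u=c|t|$,
\[
|G'(re^{it})|\le\frac{C}{u\,l(u)^2}\Bigl(1+\int_u^2\mathcal E(s)\,l(s)\,ds\Bigr).
\]
As $\int_0^sdu/(u\,l(u)^2)=1/l(s)$, the integral of the right side over $t$ is at most $C+C\int_0^2\mathcal E$.
\end{proof}

\subsection*{Towers of Pomeau--Manneville type}
\begin{proof}[Proof of Theorem \ref{PM}]
Let $X$ have type $(\alpha,c)$. It is almost renewal by Lemma \ref{walters}. By \eqref{type} it is aperiodic and $\mu(\ell>t)\le Ct^{-\alpha}$, so it is regular. Let $S_{\alpha,c}$ be the tower over i.i.d.\ lengths with generating function $1-(1-z)^\alpha$ and base measure $\kappa=c\,\Gamma(1-\alpha)/\alpha$. We show that $X$ is similar to $S_{\alpha,c}$.

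The theorem follows from this. By part (1) of Theorem \ref{main}, similarity is transitive among aperiodic almost renewal systems. The return sequence of $S_{\alpha,c}$ is asymptotic to $n^\alpha/(\kappa\Gamma(1+\alpha))$, which determines $\alpha$ and $c$. So two towers are similar exactly when their types agree, and part (2) applies.

We first make the letters regenerate, in the manner of \cite{La,Be}. Let $\phi^{(n)}(x)$ be the infimum of $\phi$ on $[x_0,\dots,x_n]$. For $n\ge1$ put $J_n=\phi^{(n)}-\phi^{(n-1)}$, so that $0\le J_n\le C\vartheta^n$. Given $x$, declare each interval of indices $[i,i+n]$ \emph{active} independently, with probability $1-e^{-J_n(\sigma^ix)}$. Call $k$ a \emph{break} if no active interval contains both $k-1$ and $k$. Given $x$, the index $0$ is a break with probability $e^{-\Phi(x)}$, where $\Phi$ is the bounded uniform limit of
\[
\Phi_k=\sum_{-k\le i<0\le i+n}J_n\circ\sigma^i .
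\]
Now $\mu(x_{-k},\dots,x_{-1}\,|\,x_{\ge0})=\exp\sum_{-k\le i<0}\phi(\sigma^ix)$, and this is $e^{\Phi_k}$ times a function of $x_{-k},\dots,x_{-1}$. Letting $k\to\infty$, we see that past and future are independent given a break. So the words between consecutive breaks are i.i.d.

Let $N$ be the number of letters in such a word. Then $\PP(N\ge k)\le Ce^{-c'\sqrt k}$. To see this, take about $\sqrt k$ indices spaced $\sqrt k$ apart. If active intervals longer than $\sqrt k/2$ are ignored, then given $x$ these indices are breaks independently, each with probability bounded below. The probability that a longer active interval meets one of them is exponentially small in $\sqrt k$.

The tower $\tilde X$ over these words is an aperiodic extension of $X$, with base measure $a/\EE N$. Let $F$ and $\tilde F$ be the generating functions of the lengths of a letter and of a word, and put $V=(1-z)^{-\alpha}$. The coefficients of $V$ decrease and are $O(n^{\alpha-1})$. So $\|(1-z^n)V\|_1\le Cn^\alpha$, and $(1-z^n)V$ vanishes at $1$. The coefficients of $1-(1-z)^\alpha$ are $(c/\kappa)n^{-1-\alpha}(1+O(1/n))$. By \eqref{type}, it follows that $(1-F)V$ lies in $\mathcal W$ and equals $\kappa/a$ at $1$.

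Let $\ell_1,\dots,\ell_N$ be the lengths of the letters of a word, and put $y_k=z^{\ell_k}$. Then
\[
1-\prod_ky_k=\sum_k(1-y_k)-\sum_{j<k}(1-y_j)(1-y_k)\prod_{i<j}y_i .
\]
By Kac's formula the first sum has expectation $\EE N\cdot(1-F)$. After multiplication by $V$, the term of the second sum with indices $j,k$ vanishes at $1$ and has norm at most $C\min(\ell_j,\ell_k)^\alpha$.

The letters are $\eps$-independent with $\eps=\sum_{n\ge1}\vari_n\phi$, by the computation in Lemma \ref{walters}. Conditioning on a break changes $\mu$ by a bounded density. Hence $\PP(\min(\ell_j,\ell_k)>t)\le Ct^{-2\alpha}$, and $\min(\ell_j,\ell_k)^\alpha$ is bounded in $L^{3/2}$. By H\"older's inequality, the expected sum of the norms is at most $C\sum_kk\,\PP(N\ge k)^{1/3}<\infty$.

Thus $(1-\tilde F)V$ lies in $\mathcal W$ and equals $\kappa\,\EE N/a$ at $1$. By Proposition \ref{wiener}, $S_{\alpha,c}$ is similar to $\tilde X$, and hence to $X$.
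\end{proof}

\subsection*{The return sequence is not enough}
For $0\le\beta<1$, let $X_\beta$ be the tower with base measure one over i.i.d.\ letters $k\geq1$ of probabilities $1/(k(k+1))$, where $\ell(1)=1$ and $\ell(k)=\lfloor4^{k+\beta}\rfloor$ for $k\ge2$. It is an aperiodic null recurrent Markov chain, whose states are the levels of the tower.

\begin{proposition}\label{example}
The systems $X_\beta$ have the same finite entropy and asymptotically equal return sequences. No two of them are similar, even after rescaling.
\end{proposition}

\begin{proof}
The entropy is that of the law of the letters, which is finite and independent of $\beta$. Since $P(\ell>n)\sim1/\log_4n$, Karamata's Tauberian theorem shows that the return sequence is asymptotic to $\log_4n$.

Among $n$ independent letters, the two largest, divided by $n$, converge in law to a pair of almost surely distinct numbers. So the ratio of the total length to the largest length tends to one in probability. Consequently, after $p$-thinning with $p\to0$, the lengths tend to infinity and $\log_4\ell$ tends to $\beta$ modulo one, in probability.

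Suppose that $X_\beta$ is similar to a rescaling of $X_{\beta'}$. Thin one of them to make the intensities equal. By Lemma \ref{match}, take an $L$-matching whose defect is at most one tenth of the intensity. Thin both tilings with common $p$-coins, as in Proposition \ref{dense}, and let $p\to0$.

The proportion of tiles of length at most $2L$ tends to zero. Hence, for at least half of the tiles of the first tiling, the two endpoints are matched to the two endpoints of a tile of the second. The lengths of two such tiles differ by at most $2L$. This forces $\beta=\beta'$.
\end{proof}

\end{document}
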